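\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcounter{contador}
\newtheorem{teo}[contador]{Theorem}
\newtheorem{propo}[contador]{Proposition}
\newtheorem{lem}[contador]{Lemma}
\newtheorem{corol}[contador]{Corollary}
\newtheorem{nota}[contador]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sel}{\oper{Sel}}
\newcommand{\oper}[1]{\operatorname{#1}}
\newcommand{\wt}{\oper{wt}}
\newcommand{\rank}{\oper{rank}}

\title{Fibers of Minimal Rank with Positive Density\\ and Rational Periodic Sequences for the Lyness Recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve of rank $r$ over $\Q(t)$. It is expected that a positive proportion of its specializations $E_t$ have rank exactly $r$. As far as we know, this had not been proved for any such curve. We prove it for a class of curves with full rational 2-torsion whose singular fibers lie over rational points. The class contains curves with $r=0,1,2$, among them the universal curve with torsion $\Z/2\Z\times\Z/6\Z$. Hence a positive proportion of the elliptic curves over $\Q$ with this torsion group have rank 0. With the recent 2-converse theorem we also obtain a positive proportion of rank 1. For the 6-periodic Lyness recurrence, these results describe the rational sequences that share a level curve with a given symmetric one.
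\end{abstract}

\noindent{\sl 2020 Mathematics Subject Classification:} 11G05, 14J27, 11N32, 39A23.

\noindent{\sl Keywords:} Lyness recurrence, elliptic surfaces, ranks of specializations, Selmer groups, Gowers norms.

\section{Introduction and main results}

The Lyness recurrence
\begin{equation}\label{ly}
x_{n+2}=\frac{a+x_{n+1}}{x_n}
\end{equation}
preserves the cubics $C_{a,h}=\{(x+1)(y+1)(x+y+a)=hxy\}$ and acts on the smooth ones by a translation. Prescribing a period imposes a relation between $a$ and $h$. Thus the search for rational periodic sequences is a problem about ranks in a one-parameter family of elliptic curves.

Gasull, Ma\~nosa and Xarles \cite{GMX} produced infinitely many members of positive rank for period 9. For period 5 they answered a question of Bastien and Rogalski \cite{BR} by exhibiting members of rank 0. Among one hundred consecutive integer levels they found 48 of rank 0 and 43 of rank 1. This suggests asking whether, in such a family, both behaviors occur with positive frequency. We say that a property holds for a \emph{positive proportion} of $t\in\Q$ if there is $c>0$ such that, for all large $H$, it holds for at least $cH^2$ fractions $t=u/v$ in lowest terms with $|u|,|v|\le H$.

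The question makes sense for any non-isotrivial elliptic curve $E$ over $\Q(t)$, of rank $r$ say. By Silverman's specialization theorem \cite{S1}, $\rank E_t(\Q)\ge r$ with finitely many exceptions. The ranks $r$ and $r+1$ are expected to account for almost all $t$, see \cite{S2,CCH}. Much is known for families of twists \cite{HB,Ka,Sm}, which are isotrivial, and for the family of all elliptic curves \cite{BS}.

For non-isotrivial one-parameter families far less is known. After a conditional result of Caro and Pasten \cite{CP}, Zywina \cite{Z1} gave in 2025 the first example with \emph{infinitely many} fibers of rank $r$. His work, and the later papers \cite{Z2,CS}, combine 2-descent with theorems on linear patterns of primes, as Koymans and Pagano \cite{KP} did for twists. In these arguments certain linear forms in $(u,v)$ take essentially prime values, so the resulting parameters have density zero. Our aim is to reach a positive proportion.

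All the statements below about minimal rank and about Selmer groups are unconditional. To turn Selmer classes into rational points we use the following theorem, which is so far available as a preprint \cite{O}, see also \cite{CS}. We indicate each statement that depends on it.
\begin{itemize}
\item[(C)] If an elliptic curve over $\Q$ has a rational point of order 2 and its $2^\infty$-Selmer group has corank at most 1, then this corank equals its rank and its Tate--Shafarevich group is finite.
\end{itemize}

We begin with the recurrence. For $a=0$ it is globally 6-periodic, and the initial condition $x_0=x_1=t$ gives the symmetric sequence
\begin{equation}\label{sym}
t,\ t,\ 1,\ 1/t,\ 1/t,\ 1,\ t,\ t,\ \dots
\end{equation}
It lies on the level $h(t)=2(t+1)^2/t$.

\begin{teo}\label{teoL}
(i) For a positive proportion of the positive rationals $t$, the sequence \eqref{sym} and its shifts are the only solutions of \eqref{ly} in nonzero rational numbers on $C_{0,h(t)}$.

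(ii) Using (C), for a positive proportion of the positive rationals $t$ the initial conditions of positive rational solutions are dense in the oval of $C_{0,h(t)}$.
\end{teo}

This is a particular case of a theorem on the surfaces
\begin{equation}\label{E}
E:\quad y^2=(x-e_1(u,v))(x-e_2(u,v))(x-e_3(u,v)),\qquad t=u/v,
\end{equation}
where the $e_i\in\Z[u,v]$ are forms of a common positive even degree. We assume that there are pairwise non-proportional primitive linear forms $L_1,\dots,L_n\in\Z[u,v]$, each one with a \emph{type} $\tau(j)\in\{1,2,3\}$, such that:
\begin{itemize}
\item[(H1)] if $\{i,k,l\}=\{1,2,3\}$, then $e_k-e_l$ is a nonzero integer times $\prod_{\tau(j)=i}L_j^{m_j}$, and all the $m_j$ are odd;
\item[(H2)] each type contains fewer than $n/2$ of the forms.
\end{itemize}
Both conditions hold whenever $(e_1-e_2)(e_2-e_3)(e_3-e_1)$ is a product of distinct rational linear factors. These surfaces have multiplicative fibers, so they are not isotrivial.

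Let $P_j\in\Z^2$ be a primitive zero of $L_j$. Set $\theta_j=(e_k-e_{\tau(j)})(P_j)$, which is the same for both $k\ne\tau(j)$. Let $\mathcal S$ be the space of the $y\in\F_2^n$ for which there are $c_1,c_2,c_3\in\Q^*$, with square product, such that
\begin{equation}\label{S}
D_i=c_i\prod_{\tau(k)\ne i}L_k^{y_k}\ \text{ has even degree for all } i,\qquad
D_{\tau(j)}(P_j)\,\theta_j^{y_j}\in\Q^{*2}\ \text{ for all } j.
\end{equation}
This is a 2-Selmer group of $E$ over $\Q(t)$, of the kind used in \cite{CSS}, and it is computed by linear algebra. Put $\sigma=\dim\mathcal S-2$. Our main result is the following.

\begin{teo}\label{main}
Let $E$ satisfy (H1) and (H2), and let $r=\rank E(\Q(t))$. Let $\Omega$ be a nonempty open subset of $\prod_{\nu\in S_0}\PP^1(\Q_\nu)$, where $S_0$ is a finite set of places. There is an integer $r_0$, with $r\le r_0\le\sigma$, such that each of the conditions
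\[
\dim\Sel_2(E_t)=r_0+2,\qquad \dim\Sel_2(E_t)=r_0+3
\]
holds, together with $t\in\Omega$, for a positive proportion of $t\in\Q$. In particular, if $\sigma\le r$ then $\rank E_t(\Q)=r$ for a positive proportion of $t\in\Q$.
\end{teo}

\begin{corol}\label{cor}
(i) For each surface in Table~1, a positive proportion of the fibers have rank exactly $r$.

(ii) Order by naive height the elliptic curves over $\Q$ with torsion $\Z/2\Z\times\Z/6\Z$. A positive proportion of them have rank 0. Using (C), a positive proportion have rank 1.
\end{corol}

\begin{center}
\begin{tabular}{|c||l|}
\hline
$r=\sigma$ & Surface\\
\hline
0 & $y^2=x\,(x+t^3(t+2))\,(x+2t+1)$\\
1 & $y^2=(x+t^2-1)\,(x+4t(t-1))\,(x+4t(t+1))$\\
2 & $y^2=x\,(x+8(t^2-4))\,(x+3(t^2-9))$\\
\hline
\end{tabular}\\[2mm]
Table 1. Surfaces with a positive proportion of fibers of rank $r$.
\end{center}

To prove Theorem~\ref{main} we take parameters for which each $L_j(u,v)$ is one large prime times a cofactor smaller than $H^{1/10}$. In contrast with prime values, these parameters have positive density. By reciprocity, their Selmer groups are determined by data attached to the cofactors, up to one Jacobi symbol that we do not control. We choose the cofactors so that the Selmer group is minimal for both values of that symbol, and only afterwards do we count the large primes.

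The matrix description and the use of auxiliary primes come from \cite{CSS,MR}, and the moment computation is modeled on \cite{HB}. The way we combine concatenation with the Gowers uniformity of the primes is taken from Green and Sawhney \cite{GS}. Estimates close to our Lemma~\ref{gow} were obtained by Shao and Ter\"av\"ainen \cite{ST}.

The paper is organized as follows. Section~\ref{prel} collects the tools. Section~\ref{mat} writes the Selmer group as the kernel of a matrix, and Section~\ref{small} makes this kernel small. Theorem~\ref{main} is proved in Section~\ref{count}. The last section deals with period 6 and with the other examples.

\section{Preliminary results}\label{prel}

\subsection{The descent map}

We write Legendre and Jacobi symbols $[a/p]$, and Hilbert symbols $(a,b)_\nu$, additively, with values in $\F_2$. For a field $F$, let $G(F)$ be the group of triples $\xi=(d_1,d_2,d_3)\in(F^*/F^{*2})^3$ with product 1. Denote by $a^{[i]}$ the triple with 1 in position $i$ and $a$ in the other two positions.

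Let $W_\nu(t)\subset G(\Q_\nu)$ be the image of $E_t(\Q_\nu)$ under $(x-e_1,x-e_2,x-e_3)$. Then
\[
\Sel_2(E_t)=\{\xi\in G(\Q):\ \xi\in W_\nu(t)\text{ for all }\nu\},\qquad \dim\Sel_2(E_t)\ge\rank E_t(\Q)+2.
\]
We recall some standard facts, see \cite{CSS}. The group $W_\nu(t)$ has the same order as $\Q_\nu^*/\Q_\nu^{*2}$. Each of its classes comes from an affine point with $y\neq0$, so it is locally constant in $t$. If $p$ is odd and divides none of the differences $e_k-e_l$, then $W_p(t)$ consists of the triples of units. Finally, $W_\nu(t)$ is isotropic for
\[
\langle\xi,\xi'\rangle_\nu=(d_1,d_2')_\nu+(d_2,d_1')_\nu ,
\]
and $\sum_\nu\langle\xi,\xi'\rangle_\nu=0$ for $\xi,\xi'\in G(\Q)$. If $p$ is odd, $\xi$ is $p^{[i]}$ times a triple of units, and $\xi'$ is a triple of units, then
\begin{equation}\label{pair}
\langle\xi,\xi'\rangle_p=[d_i'/p].
\end{equation}

\begin{lem}\label{loc}
Let $p$ be odd and $\{i,k,l\}=\{1,2,3\}$. Assume that $e_1,e_2,e_3\in\Z_p$, that $v_p(e_k-e_l)$ is odd, and that $\theta=e_k-e_i$ is a unit. Then $W_p$ consists of the $\xi$ such that $d_i\theta^{v_p(d_k)}$ is a square.
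\end{lem}

\begin{proof}
Both groups have order 4, so it suffices to check the condition for an affine point with $y\ne0$. If $v_p(x)<0$, all the $d_j$ are squares. If $x$ is integral and $x\not\equiv e_k$, then $d_k=d_l$ is a unit and $d_i=1$. If $x\equiv e_k$, then $d_i=\theta$, and we are done when $v_p(x-e_k)$ is odd. Otherwise $x-e_k$ and $x-e_l$ have even valuations while their difference has odd valuation. Their quotient is then congruent to 1, and $d_i=1$.
\end{proof}

\subsection{Quadratic characters at primes}

Put $\lambda_p=(p-1)/p^2$. Let $I_k$ be the set of primes in $(2^k,2^{k+1}]$, and let $\mu_k=\sum_{p\in I_k}\lambda_p\asymp1/k$. By a \emph{random prime of $I_k$} we mean one chosen with probabilities $\lambda_p/\mu_k$. From now on $A$ denotes an arbitrarily large constant.

\begin{lem}\label{bil}
Let $1\le k\le l$, let $p\in I_k$ and $p'\in I_l$ be independent random primes, and let $a,b$ be functions bounded by 1. Then
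\[
\Big|\E\,a(p)\,b(p')\Big(\frac{p}{p'}\Big)\Big|\ll_A k^{-A}.
\]
\end{lem}

\begin{proof}
By \cite[Lemma 4]{HB}, a bilinear form in the Jacobi symbol with bounded coefficients, over odd squarefree integers of sizes $X\le Y$, is $O(X^{31/32}Y)$. This gives the bound $O(kl\,2^{-k/32})$, which suffices if $l^{64}\le2^k$.

Otherwise, by Cauchy--Schwarz, the square of the left side is at most $\E_{p_1,p_2\in I_k}|\E_{p'}(\frac{p_1p_2}{p'})|$. The terms with $p_1=p_2$ contribute $O(k2^{-k})$. The others are $O(l^{-2A})$ by the Siegel--Walfisz theorem, because $p_1p_2\ll l^{128}$.
\end{proof}

Call a squarefree integer $a\ne1$, with $|a|\le Y^{5/4}$, \emph{$Y$-biased} if
\[
\Big|\sum_{Y^4<q\le Y^8}\lambda_q\Big(\frac aq\Big)\Big|>\frac1{10},
\]
where $q$ runs over the primes.

\begin{lem}\label{bias}
The sum of $1/|a|$ over the $Y$-biased integers is $O_A((\log Y)^{-A})$.
\end{lem}

\begin{proof}
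The symbol $(\frac a\cdot)$ is a non-principal character modulo $4|a|$. Hence $|a|^{-1}|\sum_{q\le X}(\frac aq)|$ is at most a constant times the largest error term in the prime number theorem for progressions of modulus $4|a|$, up to a negligible term. For $X\ge Y^4$ and $Y$ large, these moduli are at most $X^{1/3}$. Apply the Bombieri--Vinogradov theorem and partial summation.
\end{proof}

\subsection{Gowers uniformity of the primes in most progressions}

For a finitely supported real function $f$ on $\Z$ and $k\ge2$, put
\[
U_k(f)=\sum_{x\in\Z,\ h\in\Z^k}\ \prod_{\omega\in\{0,1\}^k}f(x+\omega\cdot h)\ \ge0 .
\]
We use three known results.

\smallskip
\noindent\emph{The generalized von Neumann inequality} (cf.\ \cite{GT}). Let $\psi_0,\dots,\psi_k$ be fixed pairwise non-proportional integer linear forms on $\Z^2$, two of which form a basis of the lattice of such forms. If the $g_i$ are bounded by 1 and supported in $[-X,X]$, then
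\begin{equation}\label{gvn}
\Big|\sum_{\mathbf m\in\Z^2}\prod_ig_i(\psi_i(\mathbf m))\Big|\ll X^2\big(X^{-k-1}U_k(g_0)\big)^{1/2^k}.
\end{equation}
This is the usual Cauchy--Schwarz argument, carried out modulo a prime of size comparable to $X$.

\smallskip
\noindent\emph{Leng's theorem} (\cite{Le}, based on \cite{LSS}; see also \cite{GS}). For a large integer $Z$ let $z(Z)=\exp((\log Z)^{1/10})$. Let $\Lambda_Z(x)$ be $\prod_{p<z(Z)}(1-1/p)^{-1}$ if $x$ has no prime factor below $z(Z)$, and 0 otherwise. Let $\Lambda$ be the von Mangoldt function, and $f_Z=(\Lambda-\Lambda_Z)\mathbf 1_{[1,Z]}/(2\log Z)$, so that $|f_Z|\le1$. Then
\begin{equation}\label{leng}
U_k(f_Z)\ll_{k,A}Z^{k+1}(\log Z)^{-A}.
\end{equation}

\smallskip
\noindent\emph{The concatenation theorem} (\cite[Section 6]{KKL}; see also \cite{GS}). Let $f$ be real, bounded by 1 and supported in $[1,Z]$. For probability measures $\alpha_1,\dots,\alpha_k$ on $\Z$, put
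\[
\langle f;\alpha_1,\dots,\alpha_k\rangle=\frac1Z\sum_x\E\prod_{\omega\in\{0,1\}^k}f(x+\omega\cdot(h-h'))\in[0,1],
\]
where all the $h_i,h_i'$ are independent and $h_i,h_i'$ have law $\alpha_i$. There are constants $b\ge2$ and $c$, depending only on $k$, with the following property. Let $(\alpha_q)$ be a finite family of uniform measures on finite subsets of $\Z$. If $\E_q\langle f;\alpha_q,\dots,\alpha_q\rangle\ge\delta$, with $k$ copies of $\alpha_q$, then
\begin{equation}\label{conc}
\E_{q_1,\dots,q_b}\big\langle f;(\alpha_{q_i}*\alpha_{q_j})_{i<j}\big\rangle\gg_k\delta^{c},
\end{equation}
where each convolution is repeated $k$ times.

\begin{lem}\label{gow}
Fix $k\ge2$, and let
\[
\Delta(Z,q)=\frac{q^k}{Z^{k+1}}\sum_{a\bmod q}U_k\big(f_Z(a+q\,\cdot)\big).
\]
Then $\sum_{q\le Z^{1/3}}\Delta(Z,q)/q\ll_A(\log Z)^{-A}$.
\end{lem}

\begin{proof}
It suffices to bound the mean of $\Delta(Z,q)$ over a dyadic range $Q<q\le2Q$ with $Q\le Z^{1/3}$. Suppose that it is at least $\delta\in(0,1]$. Let $X=\lceil c_1Z/(Q\delta)\rceil$, with $c_1$ large, and let $\alpha_q$ be uniform on $\{q,2q,\dots,Xq\}$.

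The difference of two samples of $\alpha_q$ equals $qh$ with probability $X^{-1}(1-|h|/X)$, and only $|h|\le Z/q$ matters. Therefore
\[
\langle f_Z;\alpha_q,\dots,\alpha_q\rangle=\Big(\frac Z{qX}\Big)^k\big(\Delta(Z,q)+O(\delta/c_1)\big).
\]
The left side is nonnegative, so its mean is $\gg\delta^{k+1}$. Thus the left side of \eqref{conc} is $\gg\delta^{c(k+1)}$.

Let $T\ge1$. Except for a proportion $O(1/T)$ of the tuples, all the $\gcd(q_i,q_j)$ are at most $T$. Then each $\beta=\alpha_{q_i}*\alpha_{q_j}$ satisfies
\[
\int_0^1|\hat\beta|^2\le\max\beta\ll\frac T{QX}+\frac1{X^2}\ll\frac TZ .
\]
The difference of two samples of $\beta$ has Fourier transform $|\hat\beta|^2$. Let $l=k\binom b2$, and apply Fourier inversion in each of the $l$ differences. By the Gowers--Cauchy--Schwarz inequality, inserting a linear phase in the sum defining $U_l(f_Z)$ does not increase its absolute value. So each of these tuples contributes $O((T/Z)^lU_l(f_Z)/Z)$. By \eqref{leng},
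\[
\delta^{c(k+1)}\ll T^{-1}+T^l(\log Z)^{-A}.
\]
Take $T=(\log Z)^{A/(l+1)}$.
\end{proof}

\section{The Selmer group as the kernel of a matrix}\label{mat}

\subsection{Choice of the local conditions}

Let $S$ be a finite set of places. We require it to contain $S_0$, $\infty$, the primes up to $2n$, and the primes dividing the integers in (H1), the $\theta_j$, or the $L_k(P_j)$ with $k\ne j$. For $\nu\in S$ choose $t_\nu\in\PP^1(\Q_\nu)$ with smooth fiber, so that $(t_\nu)_{\nu\in S_0}\in\Omega$. Put $W_\nu=W_\nu(t_\nu)$. Let $G_S\subset G(\Q)$ be the group of triples of $S$-units, and let $V=\{c\in G_S:\ c\in W_\nu\text{ for all }\nu\in S\}$.

We can arrange that $V$ is trivial. Indeed, let $c\in V$ have $c_i\ne1$. Choose a prime $q\notin S$ with $[c_i/q]=1$, and a form $L_j$ of type $i$. Add $q$ to $S$, choosing $t_q$ so that $q$ divides $L_j$ exactly once. Let $\xi$ belong to the new group. Reciprocity gives $\langle\xi,c\rangle_q=0$, so $\xi$ is a triple of units at $q$, by \eqref{pair} and Lemma~\ref{loc}. Thus the new group is contained in $V$, and it does not contain $c$. We repeat this finitely many times.

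The map $G_S\to\bigoplus_{\nu\in S}G(\Q_\nu)/W_\nu$ is now injective. Both sides have dimension $2|S|$, so it is bijective. Put $M_0=8\prod_{p\in S}p$. For a positive integer $a$ prime to $M_0$ there is then a unique $c(a,i)\in G_S$ such that
\[
a^{[i]}c(a,i)\in W_\nu\qquad\text{for all }\nu\in S.
\]
It is multiplicative in $a$ and depends only on $a$ modulo $M_0$.

Choose coprime integers $u_0,v_0$ with $u_0/v_0$ close to all the $t_\nu$. Let $b_j$ be the $S$-part of $L_j(u_0,v_0)$, including its sign. Let $M$ be a product of high powers of the primes in $S$, divisible by every $b_jM_0$. Choose a basis $L_{n+1},L_{n+2}$ of the integer linear forms, not proportional to any previous $L_j$. Let $\mathcal B\subset[-1,1]^2$ be a small parallelogram around a positive multiple of $(u_0,v_0)$, with sides on level lines of $L_{n+1}$ and $L_{n+2}$.

A coprime pair $(u,v)$ is \emph{admissible} if it is congruent to $(u_0,v_0)$ modulo $M$ and lies in $H\mathcal B$ for some $H>0$. For such a pair, $t\in\Omega$ and $W_\nu(t)=W_\nu$ for $\nu\in S$. Moreover the integers
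\[
N_j=L_j(u,v)/b_j\qquad(1\le j\le n)
\]
are positive, pairwise coprime, prime to $M_0$, and fixed modulo $M_0$.

\subsection{A symmetric matrix}

A \emph{labeled prime} is a prime $p\notin S$ together with a label $j\in\{1,\dots,n\}$. Its type is $i=\tau(j)$, and we put $\xi_p=p^{[i]}c(p,i)$. For distinct labeled primes $p,p'$, where $p$ has label $j$ and type $i$, define
\[
B(p,p')=[(\xi_{p'})_i/p],\qquad B(p,p)=[(\xi_p)_i\,\theta_j/p].
\]
Apply reciprocity to $\xi_p$ and $\xi_{p'}$. The places of $S$ contribute zero by isotropy, so \eqref{pair} gives $B(p,p')=B(p',p)$. Notice also that, when the types of $p$ and $p'$ differ,
\begin{equation}\label{off}
B(p,p')=[p'/p]+\text{a function of the labels and of $p,p'$ modulo $M_0$}.
\end{equation}

\begin{lem}\label{ker}
Let $(u,v)$ be admissible, with $N=N_1\cdots N_n$ squarefree, and give the label $j$ to the primes dividing $N_j$. Then $\Sel_2(E_t)$ is isomorphic to the kernel of $B=(B(p,p'))_{p,p'\mid N}$. If $\mathbf 1=(1,\dots,1)$, then
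\[
\dim\Sel_2(E_t)\equiv\omega(N)+B(\mathbf 1,\mathbf 1)\pmod 2.
\]
\end{lem}

\begin{proof}
If $p\mid N_j$, then $(u,v)\equiv wP_j$ modulo $p$ for a unit $w$. The $e_i$ have even degree, so Lemma~\ref{loc} applies with $\theta=\theta_j$ up to a square. The conditions on the valuations, together with the conditions at $S$, say that a Selmer element has the form $\prod_{p\mid N}\xi_p^{x_p}$. The remaining condition at $p$ is $\sum_{p'}B(p,p')x_{p'}=0$. This proves the first claim.

For the second one, write $\xi_p=(d_1,d_2,d_3)$ and consider the conic
\[
d_1(e_2-e_3)X^2+d_2(e_3-e_1)Y^2+d_3(e_1-e_2)Z^2=0.
\]
It is soluble at each $\nu\in S$, because $\xi_p\in W_\nu$ and $(e_2-e_3)(x-e_1)+(e_3-e_1)(x-e_2)+(e_1-e_2)(x-e_3)=0$. It is soluble at $p$, where the three coefficients have odd valuation. It is also soluble at the primes outside $S$ that do not divide $N$.

At any other prime $p'\mid N$, of type $i$, only the $i$-th coefficient has odd valuation. There the conic is soluble if and only if $[d_i/p']=0$. Hilbert reciprocity therefore gives $\sum_{p'\ne p}B(p',p)=0$.

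It follows that $B(x,x)=B(x,\mathbf 1)$ for all $x$. Modulo its kernel, a symmetric form over $\F_2$ is either alternating or has an orthonormal basis. In the first case the rank is even and $B(\mathbf 1,\mathbf 1)=0$. In the second case $\mathbf 1$ is the sum of the basis vectors. In both cases $\rank B\equiv B(\mathbf 1,\mathbf 1)$.
\end{proof}

\subsection{Eliminating the large primes}

Keep the hypotheses of Lemma~\ref{ker}, and identify a vector $x$ with $\prod\xi_p^{x_p}$. Put
\[
\eta_k=\prod_{p\mid N_k}\xi_p=L_k(u,v)^{[\tau(k)]}\,c_k' .
\]
Here $c_k'\in G_S$ does not depend on $(u,v)$, because $N_k$ is fixed modulo $M_0$.

Let $\epsilon_{jk}=1$ if $\tau(j)\ne\tau(k)$, and $\epsilon_{jk}=0$ otherwise. Define the fixed $S$-units
\[
\gamma_{jk}=(c_k')_{\tau(j)}\cdot
\begin{cases}L_k(P_j)&\text{if }\epsilon_{jk}=1,\\ \theta_j&\text{if }j=k,\\ 1&\text{otherwise.}\end{cases}
\]
For $p\mid N_j$ write $(u,v)\equiv wP_j$ modulo $p$, and put $w_p=[w/p]$. Since $L_k(u,v)\equiv wL_k(P_j)$, we get
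\begin{equation}\label{mixed}
B(\xi_p,\eta_k)=\epsilon_{jk}w_p+[\gamma_{jk}/p].
\end{equation}
Summing over $p\mid N_j$,
\begin{equation}\label{corner}
B(\eta_j,\eta_k)=\epsilon_{jk}\beta_j+[\gamma_{jk}/N_j],\qquad\text{where }\beta_j=\sum_{p\mid N_j}w_p .
\end{equation}
The Jacobi symbols in \eqref{corner} do not depend on $(u,v)$.

Let $\mathcal C$ be the set of \emph{symmetric} matrices of the form \eqref{corner}, with $\beta\in\F_2^n$ arbitrary. If $\beta$ and $\beta'$ both give symmetric matrices, then $\beta_j+\beta_j'=\beta_k+\beta_k'$ whenever $\epsilon_{jk}=1$. So $\beta+\beta'$ is a constant vector. Hence \emph{$\mathcal C$ has at most two elements}, and they differ by the matrix $(\epsilon_{jk})$. In particular they have the same sum of entries.

A \emph{configuration} $\pi$ is a finite set of distinct labeled primes, each one with a bit $w_p\in\F_2$. We denote by $s_j$ the product of its primes with label $j$, and we put
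\[
s(\pi)=s_1\cdots s_n,\qquad \wt(\pi)=\prod_{p\in\pi}\frac{\lambda_p}2 .
\]
For $C\in\mathcal C$, let $B_{\pi,C}$ be the symmetric matrix on $\F_2^n\oplus\F_2^\pi$ with diagonal blocks $C$ and $(B(p,p'))_{p,p'\in\pi}$, and with mixed entries \eqref{mixed}.

An admissible pair \emph{realizes} $\pi$ if $N_j=s_j\ell_j$ for all $j$, with $\ell_j$ a prime not in $\pi$, and its bits $w_p$ are those of $\pi$. For such a pair, the $\eta_k$ together with the $\xi_p$ for $p\in\pi$ form a basis, and $\mathbf 1$ corresponds to $\prod\eta_k$. So Lemma~\ref{ker} gives:

\begin{propo}\label{model}
If $(u,v)$ realizes $\pi$, then $\Sel_2(E_t)\cong\ker B_{\pi,C}$ for some $C\in\mathcal C$. Moreover $\dim\Sel_2(E_t)\equiv|\pi|+c_0\pmod2$, where $c_0$ depends neither on $\pi$ nor on $(u,v)$.
\end{propo}

Some vectors always belong to the kernel. Put
\[
\mathcal N=\Big\{y\in\F_2^n:\ \sum_k\epsilon_{jk}y_k=0\ \text{ and }\ \prod_k\gamma_{jk}^{y_k}\in\Q^{*2}\ \text{ for all }j\Big\}.
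\]
By \eqref{mixed} and \eqref{corner}, $\mathcal N\subset\ker B_{\pi,C}$ for all $\pi$ and $C$. Taking $c=\prod_k(c_k')^{y_k}$ in \eqref{S} shows that $\mathcal N\subset\mathcal S$.

If $y\notin\mathcal N$, some choice of labeled prime and bit makes the row \eqref{mixed} nonzero on $y$. We fix a configuration $\pi_0$ containing such a prime for each $y\notin\mathcal N$. Then
\begin{equation}\label{pi0}
\ker B_{\pi,C}\cap(\F_2^n\oplus0)=\mathcal N\qquad\text{whenever }\pi\supset\pi_0 .
\end{equation}

\section{Configurations with a small kernel}\label{small}

We first find many configurations with bounded kernel. Then we reduce the kernel by adding boundedly many primes.

\begin{propo}\label{bdd}
There are integers $R,D$ with the following property. For all large $K$, the configurations $\pi\supset\pi_0$ such that $s(\pi)\le2^{DK}$ and $\dim\ker B_{\pi,C}\le R$ for all $C\in\mathcal C$ have total weight $\gg K^n$.
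\end{propo}

\begin{proof}
Fix $k_0$ such that $2^{k_0}$ exceeds the primes of $S$ and of $\pi_0$, and $n^2\sum_{p>2^{k_0}}p^{-2}<1/10$. For each label, and each \emph{block} $k$ with $k_0\le k\le K$, take a Poisson number of points with mean $\mu_k$. Attach to each point of block $k$ a random prime of $I_k$. All these choices are independent.

Call the outcome \emph{simple} if its primes are distinct. A given set of labeled primes occurs with probability $e^{-n\sum\mu_k}\prod\lambda_p\asymp K^{-n}\prod\lambda_p$, and $\prod\lambda_p$ is the sum of its weights over all choices of bits. Adjoining $\pi_0$ and the first $n$ rows and columns increases the dimension of the kernel by at most $n+|\pi_0|$. So it suffices to prove that, with probability at least $1/2$, the outcome is simple, the product of its primes is $2^{O(K)}$, and $B=(B(p,p'))$ has a kernel of bounded size.

Call the outcome \emph{balanced} if no type contains more than half of the points. By (H2) and the law of large numbers, this has probability tending to 1. The logarithm of the product of the primes has mean $O(K)$. Hence, with probability at least $3/4$, the outcome is simple and balanced and its product is $2^{O(K)}$. By Markov's inequality, it only remains to show that
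\begin{equation}\label{mom}
\E\big(\mathbf 1_{\rm simple}\,\mathbf 1_{\rm balanced}\,|\ker B|\big)\ll1 .
\end{equation}

Fix the numbers of points in a balanced way. Let $T$ be their total, and $T_k$ the number of points in blocks at most $k$. We have
\[
|\ker B|=2^{-T}\sum_{x,x'\in\F_2^T}(-1)^{B(x,x')}.
\]
Given $(x,x')$, say that two points $p,p'$ are \emph{linked} if their types differ and $x_px'_{p'}+x_{p'}x'_p=1$. The second condition means that $(x_p,x'_p)$ and $(x_{p'},x'_{p'})$ are distinct and nonzero. Let $k(x,x')$ be the largest $k$ for which there is a linked pair in blocks at least $k$. If there is no linked pair, let it be $k_0-1$.

Suppose that $k(x,x')=k\ge k_0$. Choose such a pair, and fix the primes at all the other points. By \eqref{off}, after splitting $p$ and $p'$ into classes modulo $M_0$, the function $\mathbf 1_{\rm simple}(-1)^{B(x,x')}$ has the form $a(p)b(p')(\frac p{p'})$. Notice that the symbol vanishes for $p=p'$, as it should. By Lemma~\ref{bil} its mean is $O(k^{-A})$. This bound is trivially true also for $k=k_0-1$.

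Next we count the $(x,x')$ with $k(x,x')=k$. In the blocks above $k$ no two points are linked. So either the nonzero values $(x_p,x_p')$ in these blocks are all equal, or they all occur in a single type. This leaves at most $3\cdot2^T+3\cdot4^{T/2}$ possibilities there, and at most $6\cdot2^T4^{T_k}$ in all.

Therefore the left side of \eqref{mom} is $\ll\sum_kk^{-A}\,\E\,4^{T_k}$. Since $T_k$ is Poisson with mean at most $n\log k+O(1)$, we have $\E\,4^{T_k}\ll k^{3n}$. Take $A=3n+2$.
\end{proof}

\begin{propo}\label{steer}
Let $e\in\{0,1\}$. For all large $H$, the configurations $\pi$ such that
\[
s(\pi)\le H^{1/10},\qquad|\pi|\equiv e\!\!\pmod2,\qquad\dim\ker B_{\pi,C}\le\dim\mathcal N+1\ \text{ for all }C\in\mathcal C
\]
have total weight $\gg(\log H)^n$.
\end{propo}

\begin{proof}
Put $Y_i=2^{9^iDK}$, where $K$ is the largest integer with $Y_{R+1}\le H^{1/10}$. Thus $K\asymp\log H$. Start with the family of Proposition~\ref{bdd}, and keep the configurations for which $|\pi|$ has the parity of larger total weight. Write $\kappa_C=\dim\ker B_{\pi,C}-\dim\mathcal N$.

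We describe one step, which adds one prime. Suppose that we have a family of configurations containing $\pi_0$, with $s(\pi)\le Y=Y_i$ and total weight $\gg(\log H)^n$.

First discard those for which $M_0s(\pi)$ has a $Y$-biased divisor. The configurations with $d\mid s(\pi)$ have total weight $\ll n^{\omega(d)}d^{-1}(\log Y)^n$. By Lemma~\ref{bias} and Cauchy--Schwarz, the discarded weight is $O(1)$.

Take one of the remaining configurations. If we add a prime $q$ with label $j$ and bit 0, then $B_{\pi,C}$ acquires a new row and column. On a vector $\mathbf z=(y,x)\in\F_2^n\oplus\F_2^\pi$ the new row takes the value
\[
\rho(\mathbf z)=[a_j(\mathbf z)/q],\qquad a_j(\mathbf z)=\prod_k\gamma_{jk}^{y_k}\prod_{p\in\pi}(\xi_p)_{\tau(j)}^{x_p}.
\]
The dimension of the kernel grows by at most 1. If $\rho$ does not vanish on the old kernel, the dimension \emph{drops} by 1. To see this, let $(\mathbf z,\lambda)$ be in the new kernel, so that $B_{\pi,C}\mathbf z=\lambda\rho$. Pairing with a vector of the old kernel on which $\rho$ is nonzero gives $\lambda=0$. Hence the new kernel is $\ker B_{\pi,C}\cap\ker\rho$.

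For each $C$ with $\kappa_C>0$, choose $\mathbf z_C\in\ker B_{\pi,C}\setminus\mathcal N$. By \eqref{pi0}, it has $x_p=1$ for some $p=p_C$. There are at most two matrices $C$ and there are three types. So we can choose a label $j$ whose type differs from the types of all the $p_C$. Then $a_j(\mathbf z_C)$ has odd valuation at $p_C$, and it is not a square.

Modulo squares, the numbers $a_j(\mathbf z_C)$ and their product divide $M_0s(\pi)$. Each of them is therefore either a square or not $Y$-biased. Consider the primes $q\in(Y^4,Y^8]$ with $\rho(\mathbf z_C)=1$ for all the chosen vectors. Expanding their indicator function in characters, we find that
\[
\sum_q\lambda_q\ge\frac14\Big(\log2-\frac3{10}\Big)-o(1)>\frac1{20}.
\]
Adding any one of these primes lowers each positive $\kappa_C$ by 1, and turns each vanishing $\kappa_C$ into 0 or 1. The added prime is the largest one, so all the new configurations are distinct. They have $s(\pi)\le Y^9=Y_{i+1}$, and their total weight is again $\gg(\log H)^n$.

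After $R$ steps, and also after $R+1$ steps, all the $\kappa_C$ are at most 1. One of these two families has the required parity.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{count}

Fix $e$, and let $\Pi$ be the family in Proposition~\ref{steer}. We claim that $\gg H^2$ pairs of $H\mathcal B$ realize some $\pi\in\Pi$.

For $\pi\in\Pi$ write $s=s(\pi)$ and $X=H/s$. Let $\mathcal A(\pi)$ be the set of integer pairs in $H\mathcal B$ that are congruent to $(u_0,v_0)$ modulo $M$ and satisfy, for each $p\in\pi$ with label $j$,
\[
(u,v)\equiv wP_j\!\!\pmod p\qquad\text{for some unit $w$ with }[w/p]=w_p .
\]
These conditions define $\prod_{p\in\pi}(p-1)/2=s^2\wt(\pi)$ classes modulo $Ms$.

On $\mathcal A(\pi)$ the numbers $\ell_j=L_j(u,v)/(b_js_j)$ are integers. They satisfy $H/s_j\ll\ell_j\le Z_j$, where $Z_j=\lceil c_2H/s_j\rceil$ for a suitable constant $c_2$. On one class write $(u,v)=\mathbf r+Ms\,\mathbf m$, with $\mathbf r\in[0,Ms)^2$. Then
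\begin{equation}\label{ell}
\ell_j=a_j+q_j\psi_j(\mathbf m),\qquad q_j=s/s_j,\quad\psi_j=(M/b_j)L_j,\quad a_j=L_j(\mathbf r)/(b_js_j).
\end{equation}
The forms $\psi_j$ are fixed, and $\mathbf m$ runs over a parallelogram of size comparable to $X$. We compare the sums
\[
T(\pi)=\sum_{\mathcal A(\pi)}\prod_j\Lambda(\ell_j),\qquad T^\sharp(\pi)=\sum_{\mathcal A(\pi)}\prod_j\Lambda_{Z_j}(\ell_j).
\]

\smallskip
\noindent\emph{The main term.} Let $z=\max_jz(Z_j)$. On each class, the density of the $\mathbf m$ for which a prime $p$ divides $\ell_1\cdots\ell_n$ is 0 if $p\in S$, is $1/p$ if $p\in\pi$, and is at most $n/p$ otherwise. Recall that $S$ contains the primes up to $2n$.

The remainder term for a squarefree modulus $d\le H^{1/10}$ is $O(dX)$, and $z=H^{o(1)}$. By the fundamental lemma of the sieve \cite{FI}, there are $\gg X^2(\log z)^{-n}$ values of $\mathbf m$ for which $\ell_1\cdots\ell_n$ has no prime factor below $z$. Each of them contributes $\gg(\log z)^n$, because $\log z(Z_j)\asymp\log z$ for all $j$. Summing over the classes gives $T^\sharp(\pi)\gg H^2\wt(\pi)$. Hence
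\begin{equation}\label{mt}
\sum_{\pi\in\Pi}T^\sharp(\pi)\gg H^2(\log H)^n .
\end{equation}

\smallskip
\noindent\emph{The error term.} Replace $\Lambda$ by $\Lambda_{Z_j}$ one factor at a time. This writes $T(\pi)-T^\sharp(\pi)$ as a sum of $n$ terms. The $j$-th one contains the factor $2(\log Z_j)f_{Z_j}(\ell_j)$, and its other factors are $O(\log H)$.

On each class we apply \eqref{gvn} with $k=n+1$ to the forms $\psi_1,\dots,\psi_n,L_{n+1},L_{n+2}$. The last two carry the indicator functions that define the parallelogram. By \eqref{ell}, the class contributes
\[
\ll(\log H)^nX^2\Big(X^{-k-1}U_k\big(f_{Z_j}(a_j+q_j\,\cdot)\big)\Big)^{1/2^k}.
\]
This bound depends only on $a_j$ modulo $q_j$. That residue determines $\mathbf r$ modulo $q_j$, so it arises from at most $s_j$ classes. By H\"older's inequality, and since $X\asymp Z_j/q_j$, the $j$-th term is
\[
\ll(\log H)^n\,\frac{H^2}{s_jq_j}\,\Delta(Z_j,q_j)^{1/2^k}.
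\]

At most $2^{\omega(s_j)}(2n)^{\omega(q_j)}$ configurations have given values of $s_j$ and $q_j$. Moreover $Z_j$ depends only on $s_j$, and $q_j\le Z_j^{1/3}$. For each $s_j$, H\"older's inequality and Lemma~\ref{gow} give
\[
\sum_{q\le Z_j^{1/3}}\frac{(2n)^{\omega(q)}}q\,\Delta(Z_j,q)^{1/2^k}\ll_A(\log H)^{-A}.
\]
The sum over $s_j$ costs a factor $O((\log H)^2)$. Thus
\begin{equation}\label{et}
\sum_{\pi\in\Pi}|T(\pi)-T^\sharp(\pi)|\ll H^2 .
\end{equation}

\smallskip
\noindent\emph{End of the proof.} By \eqref{mt} and \eqref{et}, $\sum_\pi T(\pi)\gg H^2(\log H)^n$. Each summand is $O((\log H)^n)$.

For a given $\pi$, there are $O(H^{3/2})$ pairs for which some $\ell_j$ is a proper prime power. If all the $\ell_j$ are prime, a common prime factor of $u$ and $v$ lies outside $S$ and $\pi$. It then equals both $\ell_1$ and $\ell_2$, which confines $(u,v)$ to a line. Since $|\Pi|\ll H^{1/9}$, all these pairs can be ignored.

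Every remaining pair with a nonzero summand realizes $\pi$. It also determines $\pi$, whose primes are the prime factors of $N_1\cdots N_n$ up to $H^{1/10}$. This proves the claim. Distinct coprime pairs of $H\mathcal B$ give distinct values of $t$.

By Propositions~\ref{model} and~\ref{steer}, for all these $t$ the dimension of $\Sel_2(E_t)$ is $\dim\mathcal N$ or $\dim\mathcal N+1$, and it is congruent to $e+c_0$. Taking both values of $e$, we see that each of the two dimensions occurs for a positive proportion of $t$.

Put $r_0=\dim\mathcal N-2$. Then $r_0\le\sigma$, because $\mathcal N\subset\mathcal S$. By the specialization theorem, all but finitely many of the fibers with $\dim\Sel_2(E_t)=r_0+2$ satisfy $r\le\rank E_t(\Q)\le r_0$. This gives $r\le r_0$, and also the last assertion of the theorem. \qed

\section{Period 6 points and other examples}

\begin{proof}[Proof of Corollary~\ref{cor}]
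Each surface of Table~1 has two linear forms of each type, with odd exponents, so (H1) and (H2) hold. The degree condition in \eqref{S} says that the sum of the two coordinates of $y$ is the same for the three types. Hence $\dim\mathcal S\le4$. In what follows $\delta$ denotes the sum of the three coordinates of $y$ specified in each case.

For the first surface take $e_1=0$, $e_2=-u^3(u+2v)$ and $e_3=-v^3(v+2u)$. Then $e_3-e_2=(u-v)(u+v)^3$. The forms of type 3 are $u$ and $u+2v$. Their zeros are $(0,1)$ and $(-2,1)$, where $\theta_j$ equals $1$ and $-3$ respectively. Multiplying the two corresponding conditions \eqref{S}, we find that
\[
(-1)^{y_{u+v}+y_{u-v}}(-3)^{\delta}\in\Q^{*2},\qquad\delta=y_{u+2v}+y_{v+2u}+y_{u-v}.
\]
This gives two further independent linear conditions. So $\sigma\le0$, and hence $r=\sigma=0$.

The second surface is the one attached to the Diophantine triples $\{t-1,t+1,4t\}$, studied in \cite{D}. Its differences are, up to sign, $8uv$, $(u+v)(3u+v)$ and $(u-v)(3u-v)$. At the zeros $(0,1)$ and $(1,0)$ of the first one, $\theta_j$ equals $-1$ and $-3$. Comparing 3-adic valuations in \eqref{S} gives $\delta=y_v+y_{3u+v}+y_{3u-v}=0$. So $\sigma\le1$.

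Under the descent map, a 2-torsion point involves either both forms of a type or none of them. The point with $x=0$ is rational over $\Q(t)$ and involves exactly $u$, $u+v$ and $u-v$. Hence $r\ge1$.

For the third surface the differences are, up to sign, $8(u^2-4v^2)$, $3(u^2-9v^2)$ and $5(u^2-v^2)$, and $\sigma\le2$. It contains the points
\begin{align*}
&\big(12(t-2)(t-3),\ 60(t-1)(t-2)(t-3)\big),\\
&\big(2(t-2)(t-3),\ 10(t+1)(t-2)(t-3)\big).
\end{align*}
Their images involve $\{t-1,t-2,t-3\}$ and $\{t+1,t-2,t-3\}$. These are independent modulo the images of the 2-torsion, so $r\ge2$. Part (i) now follows from Theorem~\ref{main}.

The smooth fibers of the first surface have the point $(t^2,t^2(t+1)^2)$, of order 3. By Mazur's theorem their torsion group is exactly $\Z/2\Z\times\Z/6\Z$. The parameters of height at most $H$ give curves of naive height $O(H^{24})$, and each curve arises boundedly many times. There are $O(X^{1/12})$ curves with this torsion group and naive height at most $X$, see \cite{HS}. So a positive proportion of parameters gives a positive proportion of curves.

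Finally, suppose that $\dim\Sel_2(E_t)=3$. The $2^\infty$-Selmer corank is then at most 1, so by (C) the Tate--Shafarevich group is finite. Its 2-torsion has even dimension by the Cassels--Tate pairing. Therefore the rank is 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teoL}]
Put $h=h(t)$ and $\Sigma=x+y$. On $C_{0,h}$ we have $xy=\Sigma(1+\Sigma)/(h-\Sigma)$. Since $h-4=2t+2/t$, this gives
\[
(x-y)^2=\frac{\Sigma(\Sigma-2t)(\Sigma-2/t)}{\Sigma-h}.
\]
Consequently the formulas
\[
X=t(t+2)(2t+1)\,\frac{\Sigma}{\Sigma-h},\qquad Y=t(t+2)(2t+1)(t+1)^2\,\frac{x-y}{\Sigma-h}
\]
identify $C_{0,h(t)}$ with the curve $Y^2=X(X+t^3(t+2))(X+2t+1)$, the first one in Table~1. We apply Theorem~\ref{main} with $\Omega=\{t>0\}$.

When the rank is 0, the curve has exactly twelve rational points. Three of them are at infinity, three are $(0,0)$, $(-1,0)$ and $(0,-1)$, and the other six form the orbit \eqref{sym}. This proves (i).

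When the rank is 1, the rational points are dense in the identity component of the real curve. The oval in the first quadrant contains the rational point $(t,t)$, so they are dense in the oval as well. This proves (ii).
\end{proof}

\begin{nota}
(i) By the universality of the Lyness curves \cite[Theorem 3]{GMX}, the last two rows of Table~1 can also be written as one-parameter families of curves $C_{a,h}$, on which the recurrence acts by a translation of infinite order.

(ii) Our proof gives positive lower densities. It does not give the conjectured value $1/2$, because it only treats the parameters with one large prime in each linear form.

(iii) Hypothesis (H1) excludes the surfaces of periods 5, 7, 8, 9, 10 and 12, which have singular fibers over irrational points. For them the question of a positive proportion is not settled here.
\end{nota}

\end{document}
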